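# The Erdős–Sárközy reciprocal sum conjecture and the true growth of sequences with property P

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set of positive integers has property P if no element divides the sum of two larger elements. We prove the 1970 conjecture of Erdős and Sárközy that the sum of the reciprocals of such a set is bounded by an absolute constant. We also determine the largest counting function that such a set can sustain for all large $x$. With $\log_j$ denoting the $j$-fold iterated logarithm, it is
$$x\exp\left(-\frac{\log_2x\,\log_3x}{\log_4x-\log_5x-\log\log 2+o(1)}\right).$$
Both results are proved for any fixed number of summands.

## 1. Introduction

Fix $r\ge2$. A set $A\subset\mathbb N$ has **property $P_r$** if there are no elements $a<b_1<\dots<b_r$ of $A$ with $a\mid b_1+\dots+b_r$. It has **strong property $P_r$** if this remains true when the $b_j$ are allowed to coincide. Both versions of $P_2$ are called property P in the literature. Our upper bounds assume only $P_r$, and our construction has strong $P_r$. Write $A(x)=|A\cap[1,x]|$.

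### Previous results

Erdős and Sárközy [6] proved that an infinite set with property P has density zero. They conjectured that $\sum_{a\in A}1/a$ converges, and indeed is bounded by an absolute constant. The convergence question is the last of the three parts of Erdős Problem #12 [4].

When the elements of $A$ are pairwise coprime, Schoen [11] proved that $A(x)\ll x^{2/3}$ for infinitely many $x$. Baier [2] improved this to $x^{2/3}/\log x$. To my knowledge, without coprimality the density zero theorem had not been improved and the conjecture was open.

In the other direction, Erdős and Sárközy gave an example with $A(x)\gg\sqrt x/\log x$. Elsholtz and Planitzer [5] obtained $\sqrt x/(\log x)^{1/2+o(1)}$. In 2026 a construction by Google DeepMind gave $A(x)\ge x^{1-o(1)}$, settling the first two parts of Problem #12. The best bound I know of is a refinement from the discussion at [4]:
$$A(x)\ge x\exp\big(-O(\log_2x\,\log_3x)\big)\quad\text{for all large }x.\tag{1}$$

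Bedert [3] solved the finite problem. He showed that, for large $n$, a subset of $[1,n]$ with strong $P_2$ has at most $\lceil n/3\rceil$ elements.

### New results

For $k\ge0$ put $I_k=[2^k,2^{k+1})\cap\mathbb Z$ and $\delta_k(A)=|A\cap I_k|/2^k$.

**Theorem 1.** For every $r\ge2$ and $\gamma>0$ there is a constant $C(r,\gamma)$ such that every set $A$ with property $P_r$ satisfies $\sum_k\delta_k(A)^\gamma\le C(r,\gamma)$. In particular,
$$\sum_{a\in A}\frac1a\le C(r,1).$$

The case $r=2$, $\gamma=1$ is the Erdős–Sárközy conjecture. Theorem 1 follows from a sharp count of dense scales. Let $M_r(\delta)$ be the supremum, over all $A$ with property $P_r$, of the number of $k$ with $\delta_k(A)\ge\delta$.

**Theorem 2.** For fixed $r\ge2$, as $L\to\infty$,
$$\log M_r(e^{-L})=\frac{L}{\log L}\big(\log_2L-\log_3L-\log\log r+o(1)\big).$$

For real $c$ and large $L,x$ define
$$\Phi_c(L)=\frac{L}{\log L}(\log_2L-\log_3L-\log\log r+c),\qquad
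\Psi_c(x)=\frac{\log_2x\,\log_3x}{\log_4x-\log_5x-\log\log r+c}.$$

**Theorem 3.** Fix $r\ge2$.

(a) If $A$ has property $P_r$ and $\varepsilon>0$, then $A(x)\le x e^{-\Psi_\varepsilon(x)}$ for all positive integers $x$ outside a set of logarithmic density zero.

(b) There is a set $A$ with strong property $P_r$ such that, for every $\varepsilon>0$, we have $A(x)\ge xe^{-\Psi_{-\varepsilon}(x)}$ for all large $x$.

Part (b) improves the exponent in (1) by an unbounded factor, and part (a) shows that the new exponent is optimal.

### Method and credit

One step of our proof shares an idea with Bedert's. The sumset of a dense upper part of $A$ must avoid all multiples of the lower part. But such a sumset contains multiples of many smaller integers unless there is a congruence obstruction. Bedert establishes this dichotomy with a form of Freiman's $3k-4$ theorem. He handles the obstructions by adding complementary residue classes and by passing to the multiples of a fixed number.

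We work at densities tending to zero. The large sieve gives a similar dichotomy (Lemma 4). Complementary residue classes are found for many primes at once by a variant of the Sauer–Shelah–Pajor lemma [10] (Lemma 5). For related statements about shattering random sets in the Boolean cube, see [7]. The common divisor is chosen by the maximisation familiar from work on sunflowers [1]. A standard entropy argument (Lemma 7) then finishes the proof.

The construction uses the scheme behind (1), in which short blocks are labelled by congruence conditions. It also uses indicator primes, as in [5]. The labels are chosen to match our upper bound.

**Notation.** The letter $p$ denotes a prime, $v_p$ is the $p$-adic valuation, and $\Omega(n)=\sum_pv_p(n)$. Implied constants may depend on $r$ and on a fixed $\varepsilon$. We use the estimates of Chebyshev and Mertens freely.

## 2. Four lemmas

### Removing large prime factors

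Let $B$ be a subset of an interval of $N$ consecutive integers. Define
$$c_B(n)=\frac{n}{N^r}\,\#\{(b_1,\dots,b_r)\in B^r:\ n\mid b_1+\dots+b_r\}.$$
Given $R\ge1$, let $n^\flat=\prod_{p\le R}p^{v_p(n)}$.

**Lemma 4.** For every $Y\ge1$,
$$\sum_{n\le Y}|c_B(n)-c_B(n^\flat)|\le Y\Big(\frac2R+\frac{8Y}N\Big).$$

*Proof.* Put $S(\xi)=N^{-1}\sum_{b\in B}e^{2\pi ib\xi}$, so that $|S|\le1$. By orthogonality,
$$c_B(n)=\sum_{q\mid n}\ \sum_{\substack{u\bmod q\\(u,q)=1}}S(u/q)^r.$$
Let $E(q)$ be the sum of $|S(u/q)|^2$ over the reduced residues $u$ modulo $q$. The large sieve inequality [8] states that, for all $V\ge1$,
$$\sum_{q\le V}E(q)\le\frac{(N+V^2)|B|}{N^2}\le1+\frac{V^2}N.$$
A divisor of $n$ that does not divide $n^\flat$ exceeds $R$. The sum in the lemma is therefore at most $Y\sum_{R<q\le Y}E(q)/q$. The range $V<q\le2V$ contributes at most $1/V+4V/N$ to the last sum. Now add over $V=2^jR<Y$ with $j\ge0$. ∎

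### Zero sums on a random set of coordinates

Call a finite abelian group $\Gamma$ **$\alpha$-covering** if $D_1+\dots+D_r=\Gamma$ whenever $D_1,\dots,D_r\subset\Gamma$ each have more than $\alpha|\Gamma|$ elements.

**Lemma 5.** Let $0<\alpha<1$, $0<\theta\le1$ and $\rho=1-\alpha^\theta$. Let $\Gamma_1,\dots,\Gamma_n$ be $\alpha$-covering, and let $F\subset\Gamma_1\times\dots\times\Gamma_n$ have density $\beta$. Form $T\subset\{1,\dots,n\}$ by including each index independently with probability $\rho$. Then, with probability at least $\beta^\theta$, there are $f_1,\dots,f_r\in F$, not necessarily distinct, whose sum vanishes in every coordinate in $T$.

*Proof.* We define what it means for $F$ to be *$T$-thick* by recursion on $n$. For $n=0$ the product is a point, and thick means nonempty. For $n\ge1$ put
$$T'=T\setminus\{n\},\qquad F_u=\{f:(f,u)\in F\}\quad(u\in\Gamma_n).$$
Let $\varphi(T')$ be the proportion of $u\in\Gamma_n$ for which $F_u$ is $T'$-thick. We call $F$ $T$-thick if either $n\notin T$ and $\varphi(T')>0$, or $n\in T$ and $\varphi(T')>\alpha$.

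If $F^1,\dots,F^r$ are all $T$-thick, then there are $f_j\in F^j$ whose sum vanishes on $T$. Indeed, choose $u_j$ such that $F^j_{u_j}$ is $T'$-thick. If $n\in T$, the covering property lets us do this with $u_1+\dots+u_r=0$. Then apply induction to these slices.

It remains to show that $\mathbb P(F\text{ is }T\text{-thick})\ge\beta^\theta$. This is clear for $n=0$. For $n\ge1$, the conditional probability given $T'$ equals

- $0$ if $\varphi(T')=0$;
- $1-\rho=\alpha^\theta$ if $0<\varphi(T')\le\alpha$;
- $1$ if $\varphi(T')>\alpha$.

In every case it is at least $\varphi(T')^\theta$.

Let $\chi_{T'}(u)$ be the indicator that $F_u$ is $T'$-thick, and let $\beta_u$ be the density of $F_u$. Let $\|\cdot\|$ be the $L^{1/\theta}$ norm for the uniform probability measure on $\Gamma_n$. Minkowski's inequality and the induction hypothesis give
$$\mathbb E\,\varphi(T')^\theta=\mathbb E\|\chi_{T'}\|\ge\|\mathbb E\chi_{T'}\|\ge\|u\mapsto\beta_u^\theta\|=\beta^\theta.\qquad∎$$

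**Lemma 6.** A finite abelian $p$-group $\Gamma$ is $\alpha$-covering whenever $\alpha\ge1/r+1/p$.

*Proof.* Suppose $|D_j|>\alpha|\Gamma|$ for all $j$, and let $H$ be the stabiliser of $D_1+\dots+D_r$. Kneser's theorem [9, Chapter 4] states that
$$|D_1+\dots+D_r|\ge\sum_j|D_j|-(r-1)|H|.$$
If the sumset is not $\Gamma$, then $H$ is proper, so $|H|\le|\Gamma|/p$. The right side then exceeds $|\Gamma|$, which is impossible. ∎

### Coprime moduli

**Lemma 7.** Let $K>1$ and $t\ge100\log K$. Let $n_1,\dots,n_t$ be pairwise coprime positive integers with product $n$. Let $U_1,\dots,U_r$ be independent integer-valued random variables with $\mathbb P(U_j\equiv u\bmod n)\le K/n$ for all $j$ and $u$. Then for some $i$,
$$\mathbb P(n_i\mid U_1+\dots+U_r)\ge\frac1{2n_i}.$$

*Proof.* Let $\mathbf H$ denote Shannon entropy with natural logarithms. Put $\Delta_{j,i}=\log n_i-\mathbf H(U_j\bmod n_i)\ge0$. By the Chinese remainder theorem and subadditivity,
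$$\log(n/K)\le\mathbf H(U_j\bmod n)\le\sum_i\mathbf H(U_j\bmod n_i).$$
Thus $\sum_i\Delta_{j,i}\le\log K$ for each $j$. Hence some $i$ has $\Delta_{1,i}+\Delta_{2,i}\le1/50$.

By Pinsker's inequality, the law of $U_j\bmod n_i$ is within $\sqrt{2\Delta_{j,i}}$ of uniform in $\ell^1$. For $j=1,2$ this is at most $1/5$. Let $f$ and $g$ be the laws modulo $n_i$ of $U_1$ and $-(U_2+\dots+U_r)$. Since $g$ is an average of translates of the law of $-U_2$, it too is within $1/5$ of uniform. Therefore
$$\sum_u\min(f(u),g(u))=1-\tfrac12\|f-g\|_1\ge\tfrac45.$$
By Cauchy–Schwarz,
$$\sum_uf(u)g(u)\ge\sum_u\min(f(u),g(u))^2\ge\frac{16}{25n_i}.\qquad∎$$

## 3. The upper bound

**Proposition 8.** Fix $\varepsilon>0$. For all large $L$, we have $M_r(e^{-L})\le\exp\Phi_{3\varepsilon}(L)$.

### Parameters

Throughout this section $L$ is large in terms of $r$ and $\varepsilon$, and all estimates are uniform in $A$. Put
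$$\delta=e^{-L},\qquad M=\lceil\exp\Phi_{2\varepsilon}(L)\rceil,\qquad h=\lceil2L\rceil,\qquad t=\lceil300L\rceil,$$
$$z=e^{\sqrt L},\qquad Q=\prod_{p\le z}p^h,\qquad R=e^{z^2},\qquad D=\lceil z^3\rceil.$$
Then
$$M\le\delta^{-1},\qquad\log(Q/\delta)=o(\log R),\qquad QR^{h(t+1)}\le2^D.\tag{2}$$

Also $MD\le\exp\Phi_{3\varepsilon}(L)$. So suppose, for a contradiction, that $A$ has property $P_r$ and that $\delta_k(A)\ge\delta$ for more than $MD$ indices $k$. Choose a set $\mathcal K$ of $M$ such indices, all at least $D$ and pairwise at least $D$ apart. For $k\in\mathcal K$ write $B_k=A\cap I_k$ and $c_k=c_{B_k}$, where $N=2^k$. We record that
$$\text{if }k\in\mathcal K\text{ and }q\le2^D,\text{ each class modulo }q\text{ has at most }2^{k+1}/q\text{ elements in }I_k.\tag{3}$$

Factor $n^\flat=s(n)m(n)$, where
$$s(n)=\prod_{p\le z}p^{v_p(n)},\qquad m(n)=\prod_{z<p\le R}p^{v_p(n)}.$$
Let $\mathcal M$ be the set of positive integers, including $1$, whose prime factors all lie in $(z,R]$. By Mertens' theorem,
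$$\sum_{m\in\mathcal M}\frac{2^{\Omega(m)}}m\ll(\log R)^2=z^4.\tag{4}$$

### Step 1. Discarding atypical elements

For $k\in\mathcal K$, call $a\in B_k$ **regular** if the following hold.

- **(R1)** $s(a)\mid Q$ and $\Omega(m(a))\le h$. In particular $m(a)\le R^h$.
- **(R2)** $c_l(a^\flat)\le R^{-1/2}$ for every $l\in\mathcal K$ with $l>k$.
- **(R3)** For every $d\mid m(a)$, at least $\delta^22^k/(Qd)$ elements of $B_k$ are congruent to $a$ modulo $Qd$.

We show that each condition fails for only $o(\delta2^k)$ elements of $B_k$.

By (4), the number failing (R1) is at most
$$2^{k+1}\sum_pp^{-h-1}+2^{k+1}\sum_{\substack{m\in\mathcal M\\\Omega(m)>h}}\frac1m\ll2^{k-h}z^4=o(\delta2^k).$$

For (R2), let $a\in B_k$ and let $l\in\mathcal K$ exceed $k$. By property $P_r$, every tuple in $B_l^r$ whose sum is divisible by $a$ has a repeated entry. Hence
$$c_l(a)\le r^2a2^{-l}\le2r^22^{-D}\le1/R.$$
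Lemma 4, with $Y=2^{k+1}$ and $N=2^l$, now gives $\sum_{a\in B_k}c_l(a^\flat)\ll2^k/R$. By Markov's inequality and a union bound over $l$, the number failing (R2) is $O(M2^kR^{-1/2})=o(\delta2^k)$.

For (R3), fix $d\in\mathcal M$. The multiples of $d$ occupy $Q$ classes modulo $Qd$. So at most $\delta^22^k/d$ elements fail (R3) on account of this $d$. By (4), the total is $O(\delta^2z^42^k)=o(\delta2^k)$.

Thus the set $B_k^*$ of regular elements of $B_k$ satisfies
$$|B_k^*|\ge\delta2^{k-1}.\tag{5}$$
Define a measure $\mu$ on $\bigcup_{k\in\mathcal K}B_k^*$ by giving each element of $B_k^*$ mass $1/|B_k^*|$. Each block $B_k^*$ then has mass $1$.

### Step 2. A common modulus for the small primes

For a divisor $W$ of $Q$, call $a\in B_k^*$ **$W$-good** if $s(a)\mid W$ and there are $x_1,\dots,x_r\in B_k^*$, not necessarily distinct, with
$$x_1^\flat=\dots=x_r^\flat=a^\flat,\qquad W\mid x_1+\dots+x_r.\tag{6}$$

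**Claim.** For some $W\mid Q$, the set $\mathcal G$ of $W$-good elements satisfies
$$\mu(\mathcal G)\ge\exp\Big(\frac{\varepsilon L}{2\log L}\Big).\tag{7}$$

*Proof.* Put
$$\lambda=\frac L{(\log L)^2},\qquad y=2\lambda,\qquad\alpha=\frac1r+\frac1y,\qquad\theta=\frac{\Phi_\varepsilon(L)}L,\qquad\rho=1-\alpha^\theta.$$
We have $\theta\sim\log_2L/\log L\to0$ and
$$\theta\log\lambda=\log_2L-\log_3L-\log\log r+\varepsilon+o(1).$$
Consequently $\rho\sim\theta\log r$, while $\lambda^{-\theta}\sim e^{-\varepsilon}\theta\log r$. So
$$\rho\ge\lambda^{-\theta}.\tag{8}$$
Let $\mathcal P$ be the set of primes in $(y,z]$, and put $\nu(n)=\sum_{p\in\mathcal P}v_p(n)$.

Choose independent random integers $w_p\ge0$ for $p\le z$. For $p\le y$, let $w_p$ be uniform on $\{0,\dots,h\}$. For $p\in\mathcal P$, let $\mathbb P(w_p\ge j)=\rho^j$ for all $j\ge0$. Set
$$W=\prod_{p\le z}p^{\min(w_p,h)}.$$

Fix $a\in B_k^*$. Let $F(a)$ be the set of residues modulo $Q$ of those $x\in B_k^*$ with $x^\flat=a^\flat$. This is a nonempty subset of the group
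$$s(a)\mathbb Z/Q\mathbb Z\cong\prod_{p\le z}p^{v_p(a)}\mathbb Z/p^h\mathbb Z.$$
Let $\beta(a)=|F(a)|s(a)/Q$ be its density. Its projection to the coordinates in $\mathcal P$ has density at least $\beta(a)$. The factors indexed by $\mathcal P$ are $\alpha$-covering, by Lemma 6.

Consider the event that $w_p=v_p(a)$ for all $p\le y$ and $w_p\ge v_p(a)$ for all $p\in\mathcal P$. It has probability $(h+1)^{-\pi(y)}\rho^{\nu(a)}$, and it implies $s(a)\mid W$. Conditionally on this event, the set
$$T=\{p\in\mathcal P:w_p>v_p(a)\}$$
contains each prime of $\mathcal P$ independently with probability $\rho$.

By Lemma 5, with conditional probability at least $\beta(a)^\theta$ there are $x_1,\dots,x_r\in B_k^*$ with $x_j^\flat=a^\flat$ and $p^h\mid\sum_jx_j$ for all $p\in T$. For every other $p\le z$ we have $w_p=v_p(a)=v_p(x_j)$. So (6) holds. Using (8), we obtain
$$\mathbb P(a\text{ is }W\text{-good})\ge(h+1)^{-\pi(y)}\Big(\frac{\lambda^{\nu(a)}}{\beta(a)}\Big)^{-\theta}.\tag{9}$$

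We now average over $a\in B_k^*$. For fixed $k$, both $\beta(a)$ and $\nu(a)$ depend only on $q=a^\flat$. The elements $x\in B_k^*$ with $x^\flat=q$ lie in $|F(a)|$ classes modulo $Qm(a)$. By (R1), (2) and (3), their number is at most
$$\frac{2^{k+1}|F(a)|}{Qm(a)}=\frac{2^{k+1}\beta(a)}q.$$
Summing over the values of $q$ gives
$$\sum_{a\in B_k^*}\frac{\lambda^{\nu(a)}}{\beta(a)}
\le2^{k+1}\prod_{p\le R}\Big(1-\frac1p\Big)^{-1}\prod_{p\in\mathcal P}\Big(1-\frac\lambda p\Big)^{-1}
\le2^ke^{O(L/\log L)}.$$
Here the first product is $O(z^2)$. The second is $\exp(O(\lambda\log\log z))$, because $\lambda/p\le1/2$ on $\mathcal P$.

By (5), the mean of $\lambda^{\nu(a)}/\beta(a)$ over $B_k^*$ is at most $e^{L+O(L/\log L)}$. The function $u\mapsto u^{-\theta}$ is convex and decreasing. Moreover $\theta\to0$ and $\pi(y)\log(h+1)\ll L/(\log L)^2$. So (9) and Jensen's inequality give
$$\frac1{|B_k^*|}\sum_{a\in B_k^*}\mathbb P(a\text{ is }W\text{-good})\ge\exp\big(-\Phi_\varepsilon(L)-o(L/\log L)\big).$$
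Summing over the $M$ indices $k\in\mathcal K$, we get $\mathbb E\,\mu(\mathcal G)\ge\exp((\varepsilon-o(1))L/\log L)$. This proves the claim. ∎

Fix such a $W$ from now on.

### Step 3. A common divisor for the primes in $(z,R]$

For $d\in\mathcal M$ let $\mathcal G_d=\{a\in\mathcal G:d\mid a\}$. Only finitely many of these sets are nonempty. Choose $d\in\mathcal M$ maximising $L^{3\Omega(d)}\mu(\mathcal G_d)$.

By (5) and (2),
$$\mu(\mathcal G_d)\le\frac{4M}{\delta d}\le\frac4{\delta^2d}.$$
Since $L^3\le\sqrt z$, we have $L^{3\Omega(d)}\le\sqrt d$. Comparison with the choice $1\in\mathcal M$ gives
$$1\le\mu(\mathcal G)\le L^{3\Omega(d)}\mu(\mathcal G_d)\le4\delta^{-2}d^{-1/2}.$$
Therefore
$$d\le\delta^{-5},\qquad\Omega(d)\le5\sqrt L.\tag{10}$$
By (7), it follows that
$$\mu(\mathcal G_d)\ge L^{-15\sqrt L}\mu(\mathcal G)>2t.$$
Maximality also gives $\mu(\mathcal G_{dp})\le L^{-3}\mu(\mathcal G_d)$ for every prime $p\in(z,R]$.

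We choose $a_0,\dots,a_t\in\mathcal G_d$ greedily, so that they lie in distinct blocks and the numbers
$$n_i=m(a_i)/d$$
are pairwise coprime. Suppose that at most $t$ elements have been chosen. Their blocks have total mass at most $t<\mu(\mathcal G_d)/2$. By (R1), at most $th$ primes divide the numbers $n_i$ chosen so far. Each such prime $p$ excludes the set $\mathcal G_{dp}$, and these sets have total mass at most
$$thL^{-3}\mu(\mathcal G_d)<\mu(\mathcal G_d)/2.$$
So a further choice is possible.

Relabel so that $a_0$ lies in the highest of the chosen blocks, say $B_l^*$.

### Step 4. The contradiction

Since $a_0$ is $W$-good, there are $x_1,\dots,x_r\in B_l^*$ satisfying (6) with $a=a_0$. In particular $d\mid m(x_j)$ for each $j$. Put
$$X_j=\{b\in B_l:b\equiv x_j\pmod{Qd}\}.$$
By (R3), $|X_j|\ge\delta^22^l/(Qd)$. Choose $b_j\in X_j$ uniformly and independently, and let $U_j=b_j/d$, which is an integer.

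Let $n=n_1\cdots n_t$. Then $(n,Q)=1$, and $Qdn\le2^D$ by (R1) and (2). The residue of $U_j$ modulo $Q$ is fixed. So prescribing $U_j$ modulo $n$ confines $b_j$ to one class modulo $Qdn$. By (3),
$$\mathbb P(U_j\equiv u\bmod n)\le\frac{2^{l+1}/(Qdn)}{|X_j|}\le\frac{2\delta^{-2}}n.$$

Lemma 7 applies with $K=2\delta^{-2}$. It yields $i\in\{1,\dots,t\}$ such that $m(a_i)=dn_i$ divides $b_1+\dots+b_r$ with probability at least $1/(2n_i)$.

On the other hand, $W\mid Q$, so we always have
$$b_1+\dots+b_r\equiv x_1+\dots+x_r\equiv0\pmod W.$$
Since $a_i$ is $W$-good, $s(a_i)\mid W$. Hence $a_i^\flat=s(a_i)m(a_i)$ divides the sum with probability at least $1/(2n_i)$. Using $a_i^\flat\ge n_i$, then (10), then (2), we find
$$c_l(a_i^\flat)\ge\frac{a_i^\flat}{2n_i}\Big(\frac{\delta^2}{Qd}\Big)^r\ge\frac12\Big(\frac{\delta^7}Q\Big)^r>R^{-1/2}.$$
But $a_i$ is a regular element of a block below $B_l^*$. This contradicts (R2) and proves Proposition 8. ∎

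## 4. The construction

**Proposition 9.** There are a set $A$ with strong property $P_r$ and an integer $k_0$ such that, for every $\varepsilon>0$ and all large $L$,
$$\delta_k(A)\ge e^{-L}\qquad\text{whenever }k_0\le k\le\exp\Phi_{-\varepsilon}(L).$$

*Proof.* List the primes exceeding $2r$ as $p_1<q_1<p_2<q_2<\cdots$. Then $p_i,q_i\ll i\log(2i)$. For such a prime $p$, let $J_p$ be the set of residues modulo $p$ of the integers in $(0,p/r)$. We have
$$\frac{|J_p|}p\ge\frac1r\Big(1-\frac rp\Big)\ge\frac1{2r}.\tag{11}$$
We will use the following observation.

$(*)$ If $r$ residues in $\{0\}\cup J_p$ sum to zero modulo $p$, then they are all zero.

**Definition of $A$.** Let $j_0$ be a large constant. For $j\ge j_0$, write $\Lambda=j^2$ and put
$$n_j=\Big\lfloor\frac\Lambda{(\log r)\log_2\Lambda}\Big\rfloor,\qquad
s_j=\Big\lfloor\Big(1-\frac1{\log_2\Lambda}\Big)\frac\Lambda{\log\Lambda}\Big\rfloor.$$
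Then $s_j\to\infty$, $s_j=o(n_j)$, and
$$\log(n_j/s_j)=\log_2\Lambda-\log_3\Lambda-\log\log r+o(1).$$
Stirling's formula gives
$$\log\binom{n_j}{s_j}=s_j\Big(\log\frac{n_j}{s_j}+1+o(1)\Big)=\Phi_0(\Lambda)+o\Big(\frac\Lambda{\log\Lambda}\Big).\tag{12}$$

List all pairs $(j,S)$ with $j\ge j_0$, $S\subset\{1,\dots,n_j\}$ and $|S|=s_j$, in nondecreasing order of $j$. We call $j$ the *level*. If the $k$th pair is $(j,S)$, let $A_k$ consist of the integers $a\in[2^k,(1+1/r)2^k)$ such that

- $q_j\mid a$, and $a\bmod q_i\in J_{q_i}$ for $1\le i<j$;
- $p_i\mid a$ for $i\in S$, and $a\bmod p_i\in J_{p_i}$ for $i\in\{1,\dots,n_j\}\setminus S$.

Let $A=\bigcup_{k\ge1}A_k$.

**The set has strong property $P_r$.** Let $a\in A_k$, with pair $(j,S)$. Suppose that $a\mid b_1+\dots+b_r$, where all the summands lie in $A$ and exceed $a$.

Each summand has level at least $j$. So its residue modulo $q_j$ lies in $\{0\}\cup J_{q_j}$, and is zero only if its level is $j$. Since $q_j\mid a$, observation $(*)$ shows that all summands have level $j$.

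Now apply $(*)$ to $p_i$ for each $i\in S$. It shows that the set labelling each summand contains $S$, and hence equals $S$. So all summands lie in $A_k$. But then
$$ra<b_1+\dots+b_r<(r+1)2^k\le(r+1)a,$$
a contradiction.

**Density.** Let $A_k$ have a large level $j$, and again write $\Lambda=j^2$. The congruence conditions defining $A_k$ have period $\exp(O(\Lambda\log\Lambda))$. By (12),
$$k>\binom{n_{j-1}}{s_{j-1}}\ge\Lambda^2,$$
so the period is $o(2^k)$. The Chinese remainder theorem and (11) give
$$\delta_k(A)\ge\frac1{2r}\cdot\frac{(2r)^{-j}}{q_j}\cdot p_{n_j}^{-s_j}\,r^{-n_j}\prod_{i\le n_j}\Big(1-\frac r{p_i}\Big).$$
Since $\log p_{n_j}\le\log\Lambda+O(\log_2\Lambda)$, it follows that
$$-\log\delta_k(A)\le s_j\log p_{n_j}+n_j\log r+O(j)\le\Lambda+O\Big(\frac{\Lambda\log_2\Lambda}{\log\Lambda}\Big).$$

Put $g(\Lambda)=\Lambda(1+(\log\Lambda)^{-1/2})$. Choose $j_1\ge j_0$ so large that $g$ is increasing on $[j_1^2,\infty)$ and every block of level $j\ge j_1$ has density at least $e^{-g(j^2)}$. Let $k_0$ be the first index of level $j_1$.

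Given large $L$, take the largest $j$ with $g(j^2)\le L$. Every index $k$ with $k_0\le k\le\binom{n_j}{s_j}$ has level between $j_1$ and $j$, so $\delta_k(A)\ge e^{-L}$. Finally, $j^2=L(1+O((\log L)^{-1/2}))$. Hence (12) gives
$$\log\binom{n_j}{s_j}=\Phi_0(L)+o(L/\log L)\ge\Phi_{-\varepsilon}(L).\qquad∎$$

## 5. Proofs of the theorems

**Proof of Theorem 2.** Combine Propositions 8 and 9, in which $\varepsilon>0$ is arbitrary. ∎

**Proof of Theorem 1.** The function $M_r$ is nonincreasing. So Proposition 8 gives a constant $C$, depending only on $r$ and $\gamma$, such that $M_r(\delta)\le C\delta^{-\gamma/2}$ for all $0<\delta\le1$. Therefore
$$\sum_k\delta_k(A)^\gamma=\int_0^1\gamma\delta^{\gamma-1}\,\#\{k:\delta_k(A)\ge\delta\}\,d\delta\le2C.$$
The last assertion follows from $\sum_{a\in A\cap I_k}1/a\le\delta_k(A)$. ∎

**Proof of Theorem 3.** If $L=\Psi_c(x)$, then
$$\log L=\log_3x+O(\log_4x),\qquad\log_2L=\log_4x+o(1),\qquad\log_3L=\log_5x+o(1).$$
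So, for fixed $c$ and $c'$,
$$\Phi_{c'}(\Psi_c(x))=\log_2x+(c'-c+o(1))\frac{\log_2x}{\log_4x}.\tag{13}$$
Each $\Psi_c$ is eventually increasing, and $\Psi_c(x)-\Psi_{c'}(x)\to\infty$ when $c<c'$.

(a) Let $X$ be large, and put $L=\Psi_{\varepsilon/2}(X)$ and $h=\lceil2L\rceil$. Call $k$ *bad* if $\delta_i(A)\ge e^{-L}$ for some $i\ge0$ with $k-h\le i\le k$. By Theorem 2 and (13), the number of bad $k$ is at most
$$(h+1)\exp\Phi_{\varepsilon/4}(L)\le(h+1)(\log X)\exp\Big(-\frac{\varepsilon\log_2X}{5\log_4X}\Big)=o(\log X).$$

If $k$ is not bad and $x\in I_k$, then
$$A(x)\le2^{k-h}+2^{k+1}e^{-L}\le3xe^{-L}\le xe^{-\Psi_\varepsilon(X)}.$$
This is at most $xe^{-\Psi_\varepsilon(x)}$ when $x_0\le x\le X$, where $x_0$ depends only on $r$ and $\varepsilon$. Each $I_k$ has reciprocal sum at most $1$. So the exceptional $x\le X$ have reciprocal sum $o(\log X)$, as required.

(b) Take $A$ from Proposition 9. For large $x$, put $L=\Psi_{-\varepsilon/2}(x)$ and choose $k$ with $2^{k+1}\le x<2^{k+2}$. By (13),
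$$k_0\le k\le2\log x\le\exp\Phi_{-\varepsilon/4}(L).$$
Hence
$$A(x)\ge2^ke^{-L}\ge\tfrac14xe^{-L}\ge xe^{-\Psi_{-\varepsilon}(x)}.\qquad∎$$
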